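# Countably compact extensions and the independence of Nyikos's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show, relative to large cardinals, that it is consistent that every separable first-countable countably compact Hausdorff space is compact. This answers a problem of Nyikos. We also extend the embedding theorem of Bardyla, Nyikos and Zdomskyy in two directions. When $\omega_1<\mathfrak t$ and $\mathfrak d<\aleph_\omega$, the continuum can be replaced by $\mathfrak d$. The theorem also holds for Tychonoff spaces, which answers their question.

## 1. Known and new results

All spaces are Hausdorff. A first-countable countably compact space is then regular. Indeed, if $(U_n)$ is a decreasing base at a point of an open set $W$, the closed sets $\overline{U_n}\setminus W$ have empty intersection, so one of them is empty.

Call $X$ *extendable* if it is a dense subspace of a first-countable countably compact space. A *Nyikos space* is a separable first-countable countably compact space. For the cardinals $\mathfrak p\le\mathfrak t\le\mathfrak b,\mathfrak s\le\mathfrak d\le\mathfrak c$, see [vD].

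### Known results

Soukup [S] proved that $\mathfrak b=\mathfrak s=\mathfrak c$ makes every regular first-countable space of cardinality $<\mathfrak c$ extendable. He also made all regular first-countable ground-model spaces extendable by ccc forcing. Bardyla, Nyikos and Zdomskyy [BNZ, Theorem 3.3] proved:

> $\mathfrak b=\mathfrak s=\mathfrak c$ if and only if every regular first-countable space of weight $<\mathfrak c$ is extendable.

For the converse direction they gave non-extendable first-countable Tychonoff spaces of cardinalities $\mathfrak b$ and $\mathfrak s$ [BNZ, Propositions 5.1, 5.2]. They obtained Tychonoff extensions from $\mathfrak b=\mathfrak c$ together with a $P_{\mathfrak c}$-point, and asked whether $\mathfrak b=\mathfrak s=\mathfrak c$ suffices [BNZ, Theorem 3.8, Question 3.9].

Their motivation was Nyikos's problem [N], one of the twenty problems in [HM]: *does ZFC prove that there is a noncompact Nyikos space?* Examples exist if $\mathfrak t=\omega_1$ [FR] or $\mathfrak b=\mathfrak c$ [O, vD], hence whenever $\mathfrak c\le\omega_2$. Nyikos and Zdomskyy showed that under PFA every *normal* Nyikos space is compact (see [BNZ, Theorem 1.2]). To my knowledge the problem itself has remained open.

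### New results

**Theorem A.** *Let $\lambda$ be a strong limit cardinal of countable cofinality with $\lambda>\omega$ and $2^\lambda>\lambda^+$. In a ccc forcing extension, $\mathfrak p>\lambda$ and every separable regular countably compact space $Y$ with $\chi(Y)<\lambda$ is compact. In particular, every Nyikos space is compact.*

Here $\chi(Y)$ is the supremum of the characters of the points of $Y$. The hypothesis is consistent relative to a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$ [G]; see also [M]. So, relative to that assumption, the existence of a noncompact Nyikos space is independent of ZFC.

**Theorem B.** *Assume $\omega_1<\mathfrak t$ and $\mathfrak d<\aleph_\omega$. Then $\mathfrak b=\mathfrak s=\mathfrak d$ if and only if every regular first-countable space of weight $<\mathfrak d$ is extendable.*

Theorem B puts no restriction on $\mathfrak c$. It applies, for example, when $\mathfrak p=\mathfrak d=\omega_2<\mathfrak c$.

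**Theorem C.** *If $\mathfrak b=\mathfrak c$, every first-countable Tychonoff space of weight $<\mathfrak s$ embeds densely in a first-countable countably compact Tychonoff space. Consequently, all first-countable Tychonoff spaces of weight $<\mathfrak c$ have such embeddings if and only if $\mathfrak b=\mathfrak s=\mathfrak c$.*

Let $N=\omega\cup\omega_1$ be the Franklin–Rajagopalan space of a strictly $\subseteq^*$-increasing $\omega_1$-chain [FR, vD]. It is separable, first countable and locally compact, and it contains the ordinal space $\omega_1$. This copy of $\omega_1$ is closed in every first-countable space containing it. So if $N$ is extendable, there is a noncompact Nyikos space.

**Corollary D.**

1. *In the model of Theorem A, the space $N$, of size $\aleph_1$, is not extendable, although $\mathfrak b,\mathfrak s>\lambda$. So ZFC does not prove the embedding theorem for all weights $<\min(\mathfrak b,\mathfrak s)$, provided the hypothesis of Theorem A is consistent.*
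2. *If $\mathfrak d\le\omega_2$, there is a noncompact Nyikos space.*

For (2), either $\mathfrak t=\omega_1$ and [FR] applies, or $\mathfrak t=\mathfrak d=\omega_2$ and Theorem B applies to $N$.

Sections 2 and 3 prove Theorem A. Sections 4 and 5 prove Theorems B and C and can be read independently.

## 2. Theorem A from four combinatorial properties

Suppose $f$ assigns a family $f(e)\subseteq\mathcal P(\omega)$ to each finite $e\subseteq\mathcal P(\omega)$. Write $f(A)$ for $f(\{A\})$. Call $\mathcal N\subseteq\mathcal P(\omega)$ *$f$-closed* if $f(e)\subseteq\mathcal N$ for all finite $e\subseteq\mathcal N$. A family is *centered* if all its finite intersections are infinite.

**Proposition 2.1.** *Let $\lambda$ be as in Theorem A. In a ccc extension there are such an $f$, with $|f(e)|\le\lambda$ for all $e$, and a set $\Theta$ of regular cardinals cofinal in $\lambda$, satisfying the following.*

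**(P1)** *$\mathfrak p>\lambda$.*

**(P2)** *If $A,B\subseteq\omega$ are disjoint, some $H\in f(A)\cap f(B)$ satisfies $A\subseteq H$ and $H\cap B=\emptyset$.*

**(P3)** *Let $\theta\in\Theta$ and $m<\omega$, and let $\mathcal N$ be $f$-closed. Suppose that $A^l_\xi\in\mathcal N$ for $l\le m$ and $\xi<\theta$, and that*
$$\bigcap_{l\le m}\ \bigcup_{\xi<\theta}A^l_\xi=\emptyset .$$
*Then there are $I\in[\theta]^\theta$ and $H_0,\dots,H_m\in\mathcal N$ such that $\bigcap_lH_l=\emptyset$ and $A^l_\xi\subseteq H_l$ for all $l\le m$ and $\xi\in I$.*

**(P4)** *There is $\mathcal A\subseteq[\lambda]^\omega$ of size $\lambda^{++}$ such that each set of size $<\lambda$ has infinite intersection with at most $\lambda$ members of $\mathcal A$.*

Property (P2) is a form of the $\lambda^+$-Freese–Nation property of $\mathcal P(\omega)$; see [FKS, FS]. We prove the proposition in Section 3. Here we derive Theorem A from it.

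Suppose that $Y$ is separable, regular, countably compact and noncompact, with $\chi(Y)<\lambda$. Identify a countable dense subset with $\omega$; its points need not be isolated. Fix $\theta\in\Theta$ above $\chi(Y)$, and open local bases $\mathcal B_y$ of size at most $\chi(Y)$.

### Step 1. Two observations

Every infinite $E\subseteq\omega$ has an infinite subset that converges in $Y$. To see this, take an accumulation point $y$ of $E$ and apply (P1) to $\{E\cap W:W\in\mathcal B_y\}$.

Call a free ultrafilter $u$ on $\omega$ *divergent* if every $y\in Y$ has a neighbourhood $W$ with $\omega\setminus W\in u$. There is a divergent ultrafilter $u^*$. Indeed, take an open cover with no finite subcover. Choose open sets $W_y\ni y$ whose closures each lie in a member of the cover. Since $\omega$ is dense, the family $\{\omega\setminus W_y:y\in Y\}$ is centered.

### Step 2. Points that cannot be separated

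For $\gamma<\lambda$ we construct:

* a divergent ultrafilter $u_\gamma$;
* an $f$-closed Boolean subalgebra $\mathcal N_\gamma\subseteq\mathcal P(\omega)$ of size at most $\lambda$, containing the finite sets and including $\mathcal N_\beta\cup\{C_\beta\}$ for all $\beta<\gamma$;
* an infinite pseudo-intersection $C_\gamma$ of $u_\gamma\cap\mathcal N_\gamma$ that converges to a point $y_\gamma\notin\{y_\beta:\beta<\gamma\}$.

Call $B\subseteq\omega$ *$\gamma$-large* if $C_\beta\subseteq^*B$ for at least $\theta$ ordinals $\beta<\gamma$. We also require that $u_\gamma$ include
$$\mathcal F_\gamma=\{B:B\text{ is $\gamma$-large}\}\cup\bigcup_{\beta<\gamma}(u_\beta\cap\mathcal N_\beta).$$

**Claim.** *If the construction has been carried out below $\delta\le\lambda$, then $\mathcal F_\delta$ is centered.*

*Proof.* This is trivial for $\delta=0$, and $\mathcal F_{\gamma+1}\subseteq u_\gamma$. Let $\delta$ be a limit. The increasing union $\mathcal F'=\bigcup_{\gamma<\delta}\mathcal F_\gamma$ is centered. The families $u_\beta\cap\mathcal N_\beta$ increase with $\beta$ and are closed under finite intersections.

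If the claim fails, there are therefore $D\in\bigcup_{\beta<\delta}(u_\beta\cap\mathcal N_\beta)$ and $\delta$-large sets $B_1,\dots,B_m$ with $D\cap B_1\cap\dots\cap B_m$ finite. After removing a finite set from $B_1$, we may assume that this intersection is empty.

For $1\le l\le m$, choose a strictly increasing sequence $\langle\beta(l,\xi):\xi<\theta\rangle$ in $\delta$ with $C_{\beta(l,\xi)}\subseteq^*B_l$. Apply (P3) to
$$\mathcal N=\bigcup_{\gamma<\delta}\mathcal N_\gamma,\qquad A^0_\xi=D,\qquad A^l_\xi=C_{\beta(l,\xi)}\cap B_l .$$
The last sets belong to $\mathcal N$ because they are finite modifications of the $C_{\beta(l,\xi)}$. We obtain $I$ and $H_l\in\mathcal N$ with $D\cap H_1\cap\dots\cap H_m=\emptyset$ and $C_{\beta(l,\xi)}\subseteq^*H_l$ for $\xi\in I$.

Fix $l\ge1$. If the ordinals $\beta(l,\xi)$ are bounded in $\delta$, then $H_l$ is $\gamma$-large for some $\gamma<\delta$. Otherwise choose $\xi\in I$ such that $H_l\in\mathcal N_\beta$ for $\beta=\beta(l,\xi)$. As $C_\beta\subseteq^*H_l$, the complement of $H_l$ is not in $u_\beta$, so $H_l\in u_\beta\cap\mathcal N_\beta$.

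In both cases $H_l\in\mathcal F'$. This contradicts the centeredness of $\mathcal F'$. ∎

Now we perform step $\gamma$. If $\gamma<\theta$, there are no $\gamma$-large sets, and we put $u_\gamma=u^*$.

Once the first $\theta$ steps are done, we have:
$$\text{for every $y\in Y$ there is $W\in\mathcal B_y$ such that $\omega\setminus W$ is $\theta$-large.}\tag{1}$$
Indeed, each $y_\beta\ne y$ with $\beta<\theta$ lies outside $\overline W$ for some $W\in\mathcal B_y$, and one $W$ works for $\theta$ many $\beta$. So for $\gamma\ge\theta$ we let $u_\gamma$ be any free ultrafilter including $\mathcal F_\gamma$. It is divergent by (1).

In either case, choose for each $\beta<\gamma$ a neighbourhood $W$ of $y_\beta$ with $\omega\setminus W\in u_\gamma$. Take $\mathcal N_\gamma$ as required and containing all these sets $\omega\setminus W$. By (P1) and Step 1, $u_\gamma\cap\mathcal N_\gamma$ has a convergent infinite pseudo-intersection $C_\gamma$. Its limit differs from every earlier $y_\beta$. This completes the construction.

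Put $Z(B)=\{\gamma<\lambda:C_\gamma\subseteq^*B\}$, and call $B$ *small* if $|Z(B)|<\theta$. The Claim for $\delta=\lambda$ gives:
$$\text{for every $B\subseteq\omega$, either $B$ or $\omega\setminus B$ is small.}\tag{2}$$

### Step 3. The contradiction

Let $\mathcal A$ be as in (P4). For $a\in\mathcal A$, choose an accumulation point $z_a$ of the infinite set $\{y_\gamma:\gamma\in a\}$. Then
$$a\cap Z(W\cap\omega)\text{ is infinite for every open }W\ni z_a.\tag{3}$$

Let $\mathcal E_a$ consist of the sets $W\cap\omega$, the members of $f(W\cap\omega)$, and the complements of all these, for $W\in\mathcal B_{z_a}$. Put
$$F(a)=\{b\in\mathcal A: b\cap Z(H)\text{ is infinite for some small }H\in\mathcal E_a\}.$$
By (P4), $|F(a)|\le\lambda$.

Take $\mathcal A_0\subseteq\mathcal A$ of size $\lambda^+$. Choose $b\in\mathcal A\setminus\bigcup_{a\in\mathcal A_0}F(a)$, and then $a\in\mathcal A_0\setminus F(b)$. Thus $b\notin F(a)$ and $a\notin F(b)$.

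Suppose $z_a=z_b$. By (1) and (2), $W\cap\omega$ is small for some $W\in\mathcal B_{z_a}$. By (3), $b\in F(a)$, a contradiction.

Suppose $z_a\ne z_b$. Take disjoint $W\in\mathcal B_{z_a}$ and $W'\in\mathcal B_{z_b}$. By (P2) there is $H\in\mathcal E_a\cap\mathcal E_b$ that includes $W\cap\omega$ and misses $W'$. By (3), both $a\cap Z(H)$ and $b\cap Z(\omega\setminus H)$ are infinite. If $H$ is small, then $a\in F(b)$. If $\omega\setminus H$ is small, then $b\in F(a)$. By (2), this is again a contradiction.

Theorem A thus follows from Proposition 2.1.

## 3. Proof of Proposition 2.1

The forcing is a variant of the finite support iteration that adds pseudo-intersections to centered families of size $\lambda$. We give an explicit presentation, which makes amalgamation easy.

### The forcing

Work in the ground model $V$ and put $\mu=2^\lambda$. For each $\beta<\mu$, introduce *variables of level $\beta$*:
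$$x_{\beta,k}\quad(k<\omega),\qquad t_{\beta,i}\quad(i<\lambda).$$

An *assignment* is a partial function from variables to $\omega$. A *code* is a countable set $\tau\in V$ of pairs $(k,s)$, where $k\in\omega$ and $s$ is a finite assignment. Its support $\operatorname{supp}\tau$ is the countable set of variables occurring in it. For an assignment $\sigma$, put
$$\tau[\sigma]=\{k:(k,s)\in\tau\text{ for some }s\subseteq\sigma\}.$$

We have $\mu^\lambda=\mu$ and $\operatorname{cf}\mu>\lambda$. So we can list all $\lambda$-sequences of codes, allowing repetitions, as $\langle\tau_{\beta,i}:i<\lambda\rangle$ for $\beta<\mu$, in such a way that $\tau_{\beta,i}$ involves only variables of level $<\beta$.

An assignment $\sigma$ is *sound* if, whenever both variables are in its domain,
$$\sigma(x_{\beta,k})=1\ \text{ and }\ \sigma(t_{\beta,i})\le k\quad\Longrightarrow\quad k\in\tau_{\beta,i}[\sigma].\tag{4}$$
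Let $\mathbb P$ be the set of finite sound assignments, ordered by reverse inclusion.

A set $M$ of variables is *closed* if $t_{\beta,i}\in M$ implies
$$\{x_{\beta,k}:k<\omega\}\cup\operatorname{supp}\tau_{\beta,i}\subseteq M.$$
It is *full* if it is closed and is a union of whole levels. Both properties are preserved by unions. A countable set $E$ of variables has a countable closure $\operatorname{cl}E$, and lies in a full set of size at most $\lambda$.

**Lemma 3.1.** *The following hold in $V$ and in its forcing extensions.*

(a) *Every finite subset of a sound assignment $\sigma$ is included in a condition $p\subseteq\sigma$.*

(b) *The restriction of a sound assignment to a closed set is sound. Conversely, if closed sets $M_l$ cover $\operatorname{dom}\sigma$ and each $\sigma{\restriction}M_l$ is sound, then $\sigma$ is sound.*

(c) *If $S$ is full, $p,q\in\mathbb P$ and $q\supseteq p{\restriction}S$, then $p\cup(q{\restriction}S)\in\mathbb P$.*

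(d) *For regular uncountable $\theta$, every $\theta$-sequence of conditions has a subsequence of length $\theta$ all of whose finite unions are conditions.*

*Proof.* (a) If a finite $s\subseteq\sigma$ is not sound, let $\beta$ be the largest level at which (4) fails. Add finitely many witnesses from $\sigma$ to repair all failures at level $\beta$. Only variables of lower level are added, so the largest level of failure decreases. The process therefore terminates.

(b) A closed set containing $t_{\beta,i}$ contains all variables relevant to the instances of (4) for $t_{\beta,i}$.

(c) The union is a function. At levels inside $S$, (4) holds because $q{\restriction}S$ is sound. At other levels it holds because $p$ is sound.

(d) By the $\Delta$-system lemma, we may assume that the conditions are compatible as functions and that their finite sets of levels form a $\Delta$-system with root $L$. We may also assume that they have the same restriction to the countable set $\{x_{\beta,k}:\beta\in L,\ k<\omega\}$. If $x_{\beta,k}$ and $t_{\beta,i}$ both occur in a union of these conditions, they then occur together in one of them. ∎

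By (d), $\mathbb P$ is ccc. Let $G$ be generic and put $g=\bigcup G$. A condition can always be extended by giving a new $x$-variable the value $0$, or a new $t$-variable a large value. So $g$ is a total sound assignment, and $G=\{p\in\mathbb P:p\subseteq g\}$.

By the usual nice-name argument, every subset of $\omega$ in $V[G]$ is $\tau[g]$ for some code $\tau$. Likewise, every $\lambda$-sequence of subsets of $\omega$ is $\langle\tau_{\beta,i}[g]:i<\lambda\rangle$ for some $\beta$.

**Proof of (P1).** Suppose $p_0\in G$ forces $\{\tau_{\beta,i}[g]:i<\lambda\}$ to be centered. By (4), the set $E=\{k:g(x_{\beta,k})=1\}$ is almost included in each member. We show that $E$ is infinite.

Let $p\le p_0$ and $n<\omega$. There are $q\le p$ and $k>n$ such that $x_{\beta,k}\notin\operatorname{dom}p$ and $k\in\tau_{\beta,i}[q]$ whenever $t_{\beta,i}\in\operatorname{dom}p$. Let $S$ be the full set of variables of level $<\beta$. By (c), $p\cup(q{\restriction}S)$ is a condition. It remains one when we give $x_{\beta,k}$ the value $1$. By genericity, $E$ is infinite. ∎

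**Proof of (P4).** In $V$ we have $\lambda^\omega=2^\lambda\ge\lambda^{++}$. So the branches of the tree ${}^{<\omega}\lambda$ yield an almost disjoint family $\mathcal A\subseteq[\lambda]^\omega$ of size $\lambda^{++}$.

By the ccc, a set $Z\subseteq\lambda$ of size $<\lambda$ in $V[G]$ is covered by some $Z'\in V$ of size $<\lambda$. The map $a\mapsto a\cap Z'$ is injective on those $a\in\mathcal A$ for which $a\cap Z'$ is infinite. In $V$, the set $Z'$ has fewer than $\lambda$ subsets. ∎

### Interpolation

Say that $p\in\mathbb P$ *refutes* a tuple of codes $(\tau_l)_{l\le m}$ if $\bigcap_l\tau_l[q]=\emptyset$ for all $q\le p$. Equivalently, $p$ forces $\bigcap_l\tau_l[g]=\emptyset$. By (a), we then have $\bigcap_l\tau_l[\sigma]=\emptyset$ for every sound $\sigma\supseteq p$ in $V[G]$. By (b) and (c):
$$\text{if $p$ refutes $(\tau_l)$ and a full set $S$ includes their supports, then $p{\restriction}S$ refutes $(\tau_l)$.}\tag{5}$$

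Consider quadruples $(M,R,p,\tau)\in V$ in which $M$ is countable and closed, $R\subseteq M$, $p\in\mathbb P$, and $\operatorname{dom}p\cup\operatorname{supp}\tau\subseteq M$. In $V[G]$ define
$$H(M,R,p,\tau)=\bigcup\{\tau[\sigma]:\ \sigma:M\to\omega\text{ is sound and }p\cup(g{\restriction}R)\subseteq\sigma\}.$$
If $p\in G$, this set includes $\tau[g]$, as we may take $\sigma=g{\restriction}M$. Let $\mathcal H(R)$ be the family of all these sets for a fixed $R$.

**Lemma 3.2.**

(i) *$|\mathcal H(R)|\le\mathfrak c^V$.*

(ii) *Let $(M_l,R,p_l,\tau_l)$, for $l\le m$, be such quadruples, with $M_l\cap M_{l'}=R$ for $l\ne l'$. If $\bigcup_lp_l$ is a condition refuting $(\tau_l)$, then $\bigcap_lH(M_l,R,p_l,\tau_l)=\emptyset$.*

*Proof.* (i) In $V$, rename the variables of $M\setminus R$ injectively by natural numbers. The set $H(M,R,p,\tau)$ is determined by $g{\restriction}R$ and the renamed versions of $M$, $p$, $\tau$ and the map
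$$t_{\beta,i}\longmapsto\big(\langle x_{\beta,k}:k<\omega\rangle,\ \tau_{\beta,i}\big)\qquad(t_{\beta,i}\in M).$$
For fixed $R$, these data are coded by a real of $V$.

(ii) Suppose $k$ lies in the intersection, with witnesses $\sigma_l$. They agree on $R$, so $\sigma=\bigcup_l\sigma_l$ is a function. It is sound by (b). But $\sigma\supseteq\bigcup_lp_l$ and $k\in\bigcap_l\tau_l[\sigma]$, which is impossible. ∎

Work in $V[G]$. For each $A\subseteq\omega$, choose a code $\tau_A$ with $\tau_A[g]=A$, and a full set $S_A\supseteq\operatorname{supp}\tau_A$ of size at most $\lambda$. For finite $e\subseteq\mathcal P(\omega)$, let $f(e)$ be the union of the families $\mathcal H(R)$ over all $R\in V$ such that
$$R\subseteq\operatorname{cl}\Big(E\cup\bigcup_{A\in e}\operatorname{supp}\tau_A\Big)\quad\text{for some finite }E\subseteq\bigcup_{A\in e}S_A .$$
Then $|f(e)|\le\lambda\cdot\mathfrak c^V=\lambda$. Let $\Theta=\{(2^\nu)^+:\omega\le\nu<\lambda\}$, computed in $V$.

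**Proof of (P2).** Take $p\in G$ refuting $(\tau_A,\tau_B)$. Put $p_A=p{\restriction}S_A$ and $M_A=\operatorname{cl}(\operatorname{dom}p_A\cup\operatorname{supp}\tau_A)$. Define $p_B$ and $M_B$ likewise, and put $R=M_A\cap M_B$.

By (5), $p_A\cup p_B$ refutes $(\tau_A,\tau_B)$. So $H=H(M_A,R,p_A,\tau_A)\supseteq A$ is disjoint from $H(M_B,R,p_B,\tau_B)\supseteq B$. Finally, $H\in\mathcal H(R)\subseteq f(A)\cap f(B)$. ∎

**Proof of (P3).** Put $B_l=\bigcup_\xi A^l_\xi$, and let $\tau^l_\xi$ be the chosen code of $A^l_\xi$. Choose $p_\xi\in G$ that refutes $(\tau_{B_l})_{l\le m}$ and forces $\tau^l_\xi[g]\subseteq\tau_{B_l}[g]$ for every $l$. Put
$$S=\bigcup_{A\in\mathcal N}S_A,\qquad M_\xi=\operatorname{cl}\Big(\operatorname{dom}(p_\xi{\restriction}S)\cup\bigcup_{l\le m}\operatorname{supp}\tau^l_\xi\Big).$$
The set $S$ is full. Each $M_\xi$ is countable and belongs to $V$.

We first thin the $M_\xi$ to a $\Delta$-system. Their union is covered by a ground-model set of size $\theta$, which we identify with $\theta$ by a bijection in $V$. By Fodor's lemma there is $\alpha<\theta$ such that $M_\xi\cap\xi\subseteq\alpha$ for stationarily many $\xi$ of cofinality $\omega_1$. In $V$ there are fewer than $\theta$ countable subsets of $\alpha$. So $M_\xi\cap\xi$ equals a fixed $R\in V$ for $\theta$ many $\xi$. Thinning further so that $M_\xi\subseteq\eta$ whenever $\xi<\eta$, we get a $\Delta$-system with root $R$.

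By Lemmas 3.1(d) and 3.2(i), we can pass to a set $I$ of $\theta$ many of these indices such that:

* all finite unions of the $p_\xi$, for $\xi\in I$, are conditions;
* for each $l$, the set $H_l=H(M_\xi,R,p_\xi{\restriction}S,\tau^l_\xi)$ does not depend on $\xi\in I$.

Then $A^l_\xi\subseteq H_l$ for $\xi\in I$. Also $H_l\in\mathcal H(R)\subseteq\mathcal N$, because $R\subseteq M_\xi$ and $\mathcal N$ is $f$-closed.

Choose distinct $\xi_0,\dots,\xi_m\in I$. The condition $\bigcup_lp_{\xi_l}$ refutes $(\tau^l_{\xi_l})_{l\le m}$. By (5), so does its restriction to $S$. Lemma 3.2(ii) now gives $\bigcap_lH_l=\emptyset$. ∎

This proves Proposition 2.1 and Theorem A.

## 4. Proof of Theorem B

If $\mathfrak b<\mathfrak d$ or $\mathfrak s<\mathfrak d$, one of the two examples of [BNZ] is a non-extendable space of weight $<\mathfrak d$.

So assume $\omega_1<\mathfrak t$ and $\kappa=\mathfrak b=\mathfrak s=\mathfrak d<\aleph_\omega$. Let $X$ be regular and first countable, of weight $<\kappa$. Then $|X|\le\mathfrak c$. We use $\kappa<\aleph_\omega$ only through the standard fact that $[\nu]^{\le\omega}$ has a cofinal subfamily of size $<\kappa$ for every $\nu<\kappa$.

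The construction has $\kappa$ stages, each adding up to $\mathfrak c$ points. Soukup [S] adds many points at once using generic dominating reals. We use a scale instead, together with the familiar device of assigning distinct branches of $2^{<\omega}$ to distinct tasks.

### Filters and charts

Let $\mathbb B$ be the complete Boolean algebra of regular open subsets of $X$. Joins, complements and differences are taken in $\mathbb B$, and filters are proper. Identify each $x\in X$ with its neighbourhood filter in $\mathbb B$.

Give any set $Y\supseteq X$ of countably generated filters the topology with basic open sets $\{y:U\in y\}$, for $U\in\mathbb B$. Then $Y$ is first countable and has $X$ as a dense subspace. We shall check the Hausdorff property for the space we build.

For a sequence $\vec y=(y_n)$ of filters and an infinite $A\subseteq\omega$, put
$$\lim\nolimits_A\vec y=\{U: U\in y_n\text{ for almost all }n\in A\}.$$
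The sequence converges along $A$ to $y$ exactly when $y\subseteq\lim_A\vec y$.

A filter *decides* $U$ if it contains $U$ or $-U$. It decides a subalgebra $K$ if it decides all its elements. A filter $y$ is *based in* $K$ if it decides $K$ and is generated by $y\cap K$.

A *chart* is a subalgebra of $\mathbb B$ obtained by the following rules.

1. Every countable subalgebra is a chart.
2. The algebra generated by countably many charts is a chart.
3. Let $K$ be a chart. To each ultrafilter $q$ of $K$ *attach* a countable, possibly empty, set $E_q\subseteq\mathbb B$ such that $U-W\in K$ for all $U\in E_q$ and $W\in q$. The algebra $K'$ generated by $K\cup\bigcup_qE_q$ is a chart.

In rule 3, a filter including $q$ decides every $U\in E_{q'}$ with $q'\ne q$. Indeed, take $W\in q'\setminus q$; below $-W$, the element $U$ agrees with $U-W\in K$. Hence
$$\text{a filter that includes $q$ and decides every member of $E_q$ decides $K'$.}\tag{6}$$

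It follows by induction that every ultrafilter of a chart is countably generated. Each chart comes with a construction, which gives it a countable ordinal *rank* greater than the ranks of the charts it is built from.

**Lemma 4.1.** *Let $\mathcal K$ be a family of fewer than $\kappa$ charts and let $\vec y$ be a sequence of filters. Every infinite subset of $\omega$ has an infinite subset $A$ such that $\lim_A\vec y$ decides each $K\in\mathcal K$ that all the $y_n$ decide.*

*Proof.* Discard the charts not decided by all the $y_n$. Add the countably many charts used in constructing each remaining one. We build a $\subseteq^*$-decreasing sequence $(A_\nu)_{\nu<\omega_1}$ inside the given set such that $\lim_{A_\nu}\vec y$ decides the charts of rank at most $\nu$ in the family.

At step $\nu$, take a pseudo-intersection of the earlier sets. By (6), each chart of rank $\nu$ leaves only countably many elements $U$ to be decided. Choose an infinite subset $A_\nu$ split by none of the corresponding sets $\{n:U\in y_n\}$. There are fewer than $\mathfrak s$ of them.

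Finally, $\mathfrak t>\omega_1$ gives a pseudo-intersection of all the $A_\nu$. ∎

**Lemma 4.2.** *There are a family $\mathcal Z$ of fewer than $\kappa$ subsets of $X$, and countable charts $K_Z$ for $Z\in\mathcal Z$, with the following properties. Every countable subset of $X$ lies in some $Z\in\mathcal Z$, and all points of $Z$ are based in $K_Z$.*

*Proof.* Fix a base of fewer than $\kappa$ regular open sets, and a cofinal family of fewer than $\kappa$ of its countable subfamilies $\mathcal U$. Let $X_{\mathcal U}$ be the set of points at which $\mathcal U$ includes a local base. This subspace is regular and second countable, so we regard it as a subspace of $\mathbb R^\omega$.

Fix pairwise disjoint countable dense sets $Q_\xi\subseteq\mathbb R$ for $\xi<\omega_1$. Let $\mathcal Z$ consist of the zero-dimensional spaces $Z=X_{\mathcal U}\cap(\mathbb R\setminus Q_\xi)^\omega$. Every countable subset of $X$ lies in one of them.

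Let $C$ range over a countable clopen base of such a $Z$. In a regular space, two separated Lindelöf sets have disjoint neighbourhoods. So there is $W_C\in\mathbb B$ with $C\subseteq W_C$ and $Z\setminus C\subseteq-W_C$. Let $K_Z$ be generated by the sets $W_C\cap U$ with $C\subseteq U\in\mathcal U$. Each point of $Z$ decides these sets and has a local base among them. ∎

### The framework of the recursion

Choose increasing families $\mathcal M_\gamma$, for $\gamma<\kappa$, with $\mathcal M_\gamma$ cofinal in $[\gamma]^{\le\omega}$ and of size $<\kappa$. Take unions at ordinals of uncountable cofinality. For each $a$ in these families and each $\beta\in a$, fix $a_\beta\in\mathcal M_\beta$ with $a\cap\beta\subseteq a_\beta$.

We build $Y_\gamma=X\cup\bigcup_{\beta<\gamma}L_\beta$, where $|L_\beta|\le\mathfrak c$. Each point of $L_\beta$ comes with a sequence of *parents* in $Y_\beta$.

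Let $Y(Z,a)$ be the least set that includes $Z$ and contains every point of $\bigcup_{\beta\in a}L_\beta$ all of whose parents it contains. By closing under parents, we see that every countable subset of $Y_\gamma$ lies in some $Y(Z,a)$ with $Z\in\mathcal Z$ and $a\in\mathcal M_\gamma$.

At stage $\beta$ we also define charts $K^\beta(Z,a)$ for $Z\in\mathcal Z$ and $a\in\mathcal M_\beta$. Let $K(Z,a)$ be the chart generated by $K_Z$ and the $K^\beta(Z,a_\beta)$ for $\beta\in a$. Let $\mathcal K_\gamma$ consist of:

* all $K_Z$;
* all $K(Z,a)$ with $a\in\mathcal M_\gamma$;
* all $K^\beta(Z,a)$ with $\beta<\gamma$ and $a\in\mathcal M_\beta$.

These families have size $<\kappa$. They increase with $\gamma$ and are continuous at ordinals of uncountable cofinality. We maintain two conditions.

**(I)** Each $y\in L_\beta$ decides every chart in $\mathcal K_\beta$ that all its parents decide.

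**(II)** For $a\in\mathcal M_\beta$, all points of $Y(Z,a\cup\{\beta\})$ are based in $K^\beta(Z,a)$.

If these hold below $\gamma$, then
$$\text{for $a\in\mathcal M_\gamma$, all points of $Y(Z,a)$ are based in $K(Z,a)$.}\tag{7}$$
Indeed, let $\beta\in a$. The points of $Y(Z,a)\cap Y_{\beta+1}$ are based in $K^\beta(Z,a_\beta)$ by (II). Later points of $Y(Z,a)$ decide this chart by (I) and induction. The same reasoning applies to $K_Z$. So each point decides all the generating charts and is based in one of them.

Distinct filters based in a common chart contain disjoint elements. Thus (7) also shows that $Y_\gamma$ is Hausdorff.

### Stage $\gamma$: the new points

Since $\mathfrak b=\mathfrak d$, we can fix strictly increasing functions $d_\gamma\in\omega^\omega$, for $\gamma<\kappa$, such that every $h\in\omega^\omega$ satisfies $h\le^*d_\gamma$ for all large $\gamma$.

Partition $\omega$ into intervals of the form $[i,d_\gamma(i)]$, called *$\gamma$-blocks*, and index them bijectively by $2^{<\omega}$. For $r\in2^\omega$, let $T_r$ be the union of the blocks indexed by initial segments of $r$. For $s\in2^{<\omega}$, let $T^s$ be the union of the blocks whose index extends $s$. Then $T_r\subseteq^*T^s$ if $s\subseteq r$, and $T_r\cap T^s=\emptyset$ otherwise.

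For each ultrafilter $q$ of a chart, fix once and for all a decreasing base $(W^q_i)$ with $W^q_0=X$. Put $R^q_i=W^q_i-W^q_{i+1}$.

Let $\vec y$ be a sequence in $Y_\gamma$ with no subsequence converging in $Y_\gamma$. Suppose that it lies in $Y(Z,a)$, where $a\in\mathcal M_\gamma$, and that $q=K(Z,a)\cap\lim_A\vec y$ is an ultrafilter. By (7),
$$z\cap K(Z,a)\ne q\quad\text{for all }z\in Y(Z,a),\tag{8}$$
since otherwise $\vec y$ would converge to $z$ along $A$. In particular, each $y_n$ contains exactly one $R^q_i$. Write $i=\rho(n)$, suppressing the dependence on $(Z,a)$ and $q$. Then $\rho(n)\to\infty$ along $A$.

Call an infinite set $A$ *$\gamma$-good* for such a sequence $\vec y$ if:

* $\lim_A\vec y$ decides every chart in $\mathcal K_\gamma$ that all the $y_n$ decide; and
* whenever $a\in\mathcal M_\gamma$ and $\vec y$ lies in $Y(Z,a)$, the numbers $n$ and $\rho(n)$ lie in the same $\gamma$-block for almost all $n\in A$.

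Call $\vec y$ *$\gamma$-rich* if every $T_r$ includes a $\gamma$-good set. There are at most $\mathfrak c$ rich sequences. Assign distinct reals $r$ to them, and choose for each a good set $A\subseteq T_r$. For each rich sequence $\vec y$ we now define a point $y\in L_\gamma$ with parents $\vec y$.

Let $(U^n_i)_{i<\omega}$ be a decreasing base of $y_n$. Using $\kappa=\mathfrak b$, choose $g_0\le g_1\le\cdots$ in $\omega^A$ as follows.

* Choose $g_0$ so that $U^n_{g_0(n)}\subseteq W$ for almost all $n\in A$, whenever $K\in\mathcal K_\gamma$ is decided by all the $y_n$ and $W\in K\cap\lim_A\vec y$. It suffices to consider countably many $W$ for each $K$.
* Given $g_j$, consider each pair $(Z,a)$ with $a\in\mathcal M_\gamma$ and $\vec y$ in $Y(Z,a)$. By (7), choose $W_{j,n}\in y_n\cap K(Z,a)$ with
$$W_{j,n}\subseteq U^n_{g_j(n)}\cap R^q_{\rho(n)} .$$
Then choose $g_{j+1}$ so that, for each such pair, $U^n_{g_{j+1}(n)}\subseteq W_{j,n}$ for almost all $n\in A$.

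Let $y$ be generated by the elements $\bigvee_{n\in A\setminus k}U^n_{g_j(n)}$ for $j,k<\omega$. Then $y\subseteq\lim_A\vec y$, so $y$ is a proper filter and $\vec y$ converges to it along $A$. The choice of $g_0$ gives (I). For each pair $(Z,a)$ as above, the elements
$$O_{j,k}=\bigvee_{n\in A\setminus k}W_{j,n}$$
also generate $y$.

### Stage $\gamma$: the new charts

Fix $Z$ and $a\in\mathcal M_\gamma$, and put $K=K(Z,a)$. Consider the new points $y$ whose parents lie in $Y(Z,a)$. To each of their ultrafilters $q=y\cap K$, attach the elements
$$S^q_s=\bigvee_{i\in T^s}R^q_i\qquad(s\in2^{<\omega}).$$
Each $W\in q$ includes almost all the $R^q_i$, so $S^q_s-W\in K$. Rule 3 therefore gives a chart $K_1$.

Let $y$ be one of these new points, with assigned real $r$. By goodness, $y$ includes the filter generated by the elements $\bigvee_{i\in T_r\setminus k}R^q_i$, for $k<\omega$. That filter includes $q$. It contains $S^q_s$ if $s\subseteq r$, and $-S^q_s$ otherwise. By (6), it decides $K_1$. This has two consequences for the ultrafilter $q_1=y\cap K_1$.

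* Different rich sequences give different ultrafilters $q_1$.
* Each $W\in q_1$ includes $R^q_i$ for almost all $i\in T_r$. So, for each $j$, it includes $W_{j,n}$ for almost all $n\in A$. Hence $O_{j,k}-W\in K_1$.

We may therefore attach the elements $O_{j,k}$ of $y$ to $q_1$ and apply rule 3 again. Call the resulting chart $K^\gamma(Z,a)$.

By (6), each of these new points is based in $K^\gamma(Z,a)$. By (8), nothing was attached, at either step, to the ultrafilter of a point of $Y(Z,a)$. So these old points are also based in $K^\gamma(Z,a)$. This proves (II).

Every countable subset of $Y_\gamma$ lies in some $Y(Z,a)$. So the argument also shows that different rich sequences give different points, none of them in $Y_\gamma$. The recursion is complete.

### Sequential compactness

The space $Y=\bigcup_{\gamma<\kappa}Y_\gamma$ is Hausdorff and first countable, and $X$ is dense in it. Suppose that a sequence $\vec y$ in $Y$ has no convergent subsequence. We show that it is $\gamma$-rich for some $\gamma$, which is a contradiction.

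For $\xi<\omega_1$, choose increasing ordinals $\gamma_\xi<\kappa$, $\subseteq^*$-decreasing infinite sets $A_\xi$, and a $\le^*$-increasing sequence of strictly increasing functions $h_\xi$. Start with $\vec y$ in $Y_{\gamma_0}$, and arrange the following.

1. The set $A_\xi$ satisfies Lemma 4.1 for $\mathcal K_{\gamma_\xi}$.
2. Whenever $a\in\mathcal M_{\gamma_\xi}$ and $\vec y$ lies in $Y(Z,a)$, we have $\rho(n)\le h_\xi(n)$ and $n\le h_\xi(\rho(n))$ for almost all $n\in A_\xi$. This is possible because there are fewer than $\mathfrak b$ such functions $\rho$, each finite-to-one on $A_\xi$.
3. For every $\gamma\ge\gamma_{\xi+1}$, the function $d_\gamma$ eventually dominates
$$i\longmapsto h_\xi\big(\min\{n\in A_\xi:n>h_\xi(i)\}\big).$$

Let $\gamma=\sup_\xi\gamma_\xi<\kappa$. Let $B_\xi$ be the set of $n\in A_\xi$ whose $\gamma$-block $[i,j]$ satisfies $h_\xi(i)<n$ and $h_\xi(n)\le j$.

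The sets $B_\xi$ are $\subseteq^*$-decreasing. By condition 3, each meets almost every $\gamma$-block. For each $\rho$ in condition 2 and almost all $n\in B_\xi$, we have $i<\rho(n)\le j$, so $\rho(n)$ lies in the block of $n$.

Let $r\in2^\omega$. Since $\mathfrak t>\omega_1$, the infinite sets $B_\xi\cap T_r$ have an infinite pseudo-intersection $A\subseteq T_r$. As $\mathcal M_\gamma=\bigcup_\xi\mathcal M_{\gamma_\xi}$ and $\mathcal K_\gamma=\bigcup_\xi\mathcal K_{\gamma_\xi}$, the set $A$ is $\gamma$-good. Thus $\vec y$ is $\gamma$-rich. ∎

## 5. Proof of Theorem C

We prove a more general statement. The idea of adjoining an interval of limit points comes from the locally compact case in [BNZ].

**Proposition 5.1.** *Assume $\mathfrak b=\mathfrak c$. Suppose a first-countable space $X$ has a sequentially compact compactification $K_0$ of weight $<\mathfrak c$. Then $X$ embeds densely in a first-countable countably compact Tychonoff space.*

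The cube $[0,1]^\nu$ is sequentially compact for $\nu<\mathfrak s$ [vD]. So the proposition gives the first assertion of Theorem C. The second assertion then follows from the two examples of [BNZ].

*Proof.* We build a continuous inverse system of compact spaces $K_\alpha$, for $\alpha\le\mathfrak c$, with surjective bonding maps and $w(K_\alpha)<\mathfrak c$ for $\alpha<\mathfrak c$. We also build sets $X_\alpha\subseteq K_\alpha$, each consisting of at most $\mathfrak c$ many $G_\delta$-points. These points have countable character, by compactness.

Start with $X_0=X$. Its points have countable character in $K_0$ because $X$ is dense and first countable.

Each point of $X_\beta$ will have a unique preimage in every later $K_\alpha$, and we identify it with that preimage. The identification preserves the topology of $X_\beta$, since the bonding maps are closed. At limits put $X_\alpha=\bigcup_{\beta<\alpha}X_\beta$.

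A successor step will either change nothing or have the following form. The map $K_{\alpha+1}\to K_\alpha$ has just one nontrivial fibre, lying over a point outside $X_\alpha$. The set $X_{\alpha+1}$ consists of $X_\alpha$ and all but one point of that fibre.

**Claim.** *If a sequence in $X_\alpha$ has no cluster point in $X_\alpha$ and its image in $K_0$ converges, then it converges in $K_\alpha$.*

By compactness, cluster points lift along the bonding maps. So the image of the sequence in $K_\beta$ has no cluster point in $X_\beta$, for any $\beta\le\alpha$. We show by induction that this image converges. Limit steps are immediate. In $K_{\beta+1}$, all its cluster points lie in a single fibre and outside $X_{\beta+1}$, so there is only one. This proves the claim.

Since $\mathfrak c=\mathfrak b$ is regular, standard bookkeeping lets us consider every sequence in $X_{\mathfrak c}$ at some stage $\alpha$ at which it lies in $X_\alpha$. If it has a cluster point in $X_\alpha$, do nothing. Otherwise, by the claim, it has a subsequence $(z_n)$ converging to some $p\in K_\alpha\setminus X_\alpha$.

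Each $z_n$ has a countable local base, and $p$ has a local base of size $<\mathfrak b$. So there are open sets $U_n\ni z_n$, with $p\notin\overline{U_n}$, such that every neighbourhood of $p$ includes almost all the $U_n$. In particular, $(U_n)$ is locally finite in $K_\alpha\setminus\{p\}$.

Choose continuous functions $\varphi_n:K_\alpha\to[0,1]$ that vanish outside $U_n$ and satisfy $\varphi_n(z_n)=1$. Then $\varphi=\max_n\varphi_n$ is continuous on $K_\alpha\setminus\{p\}$. Put
$$K_{\alpha+1}=\{(x,\varphi(x)):x\ne p\}\cup(\{p\}\times[0,1]),\qquad X_{\alpha+1}=X_\alpha\cup(\{p\}\times(0,1]).$$

The space $K_{\alpha+1}$ is closed in $K_\alpha\times[0,1]$, and in it $z_n\to(p,1)$. For $t>0$, the point $(p,t)$ is the only point of $K_{\alpha+1}$ whose second coordinate is $t$ and whose first coordinate lies outside $\bigcup_n\overline{U_n}$. So it is a $G_\delta$-point, as required.

The space $X_{\mathfrak c}$ is Tychonoff, first countable and countably compact. The closure of $X$ in it is the desired extension. ∎

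## 6. What remains open

I do not know whether the conclusion that all Nyikos spaces are compact requires large cardinals. I also do not know whether either of the hypotheses $\omega_1<\mathfrak t$ and $\mathfrak d<\aleph_\omega$ can be removed from Theorem B.

## References

[BNZ] S. Bardyla, P. Nyikos, L. Zdomskyy, *Countably compact extensions and cardinal characteristics of the continuum*, arXiv:2404.09004.

[vD] E. K. van Douwen, *The integers and topology*, in: Handbook of Set-Theoretic Topology, North-Holland, 1984.

[FR] S. P. Franklin, M. Rajagopalan, *Some examples in topology*, Trans. Amer. Math. Soc. 155 (1971).

[FKS] S. Fuchino, S. Koppelberg, S. Shelah, *Partial orderings with the weak Freese–Nation property*, Ann. Pure Appl. Logic 80 (1996).

[FS] S. Fuchino, L. Soukup, *More set-theory around the weak Freese–Nation property*, arXiv:math/9605208.

[G] M. Gitik, *The negation of the singular cardinal hypothesis from $o(\kappa)=\kappa^{++}$*, Ann. Pure Appl. Logic 43 (1989).

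[HM] M. Hrušák, J. T. Moore, *Introduction: twenty problems in set-theoretic topology*, in: Open Problems in Topology II, Elsevier, 2007.

[M] M. Magidor, *On the singular cardinals problem I*, Israel J. Math. 28 (1977).

[N] P. Nyikos, *On first countable, countably compact spaces III: the problem of obtaining separable noncompact examples*, in: Open Problems in Topology, North-Holland, 1990.

[O] A. J. Ostaszewski, *On countably compact, perfectly normal spaces*, J. London Math. Soc. (2) 14 (1976).

[S] L. Soukup, *Nagata's conjecture and countably compactifications in generic extensions*, arXiv:math/0610432.
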